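# Fluctuations in the single ring theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the log-determinant of a large bi-unitarily invariant matrix with prescribed singular values converges to a logarithmically correlated Gaussian field on the ring that carries the eigenvalues. The limit is the Gaussian free field with an explicit smooth radial component removed. This answers a question of Benaych-Georges and Rochet, who treated analytic test functions.

The central limit theorem requires no regularity of the singular value distribution. It covers test functions that cross both edges of the ring, and it holds in the bulk on all scales $\ell\gg N^{-1/2}\log N$.

The proof generates the Haar measure by a Brownian motion on $U(N,N)$ and writes the log-determinant as a stochastic integral along a characteristic of this flow. A sharp variance inequality, valid in every dimension, shows that the microscopic scales do not contribute.

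**Contents.** 1. Introduction. 2. Main results. 3. Matching of variances: proof of Theorems 2.2–2.3. 4. The log-determinant along the dynamics. 5. Variance bounds. A. The radial kernel. B. A null vector estimate.

## 1. Introduction

**1.1. The single ring and the Gaussian free field.** Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of a complex Ginibre matrix. Rider and Virág [RV] showed that, for smooth $f$ supported in the unit disk, the centered sum $\sum f(\lambda_i)$ is asymptotically Gaussian with variance
$$\frac1{4\pi}\int|\nabla f|^2=-\frac1{8\pi^2}\iint\Delta f(z)\Delta f(w)\log|z-w|\,dz\,dw.\tag{1.1}$$

The Ginibre matrix has independent entries, and its law is invariant under left and right multiplication by unitary matrices. Keeping only the second property leads to the model
$$X=UTV,\qquad T=\operatorname{diag}(\sigma_1,\dots,\sigma_N)\ge0,\tag{1.2}$$
where $U,V$ are independent Haar unitary matrices.

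Suppose that $\mu_N=\frac1N\sum\delta_{\sigma_i^2}$ converges to a measure $\mu$. The single ring theorem [FZ, GKZ, RuV] says that the eigenvalues fill the annulus
$$\mathbb A=\{r_-<|z|<r_+\},\qquad r_+^2=\int x\,d\mu,\qquad r_-^{-2}=\int x^{-1}d\mu\in(0,\infty].$$
To describe their limiting law, set for $y,y'>0$
$$q(y)=\int\frac{y\,d\mu(x)}{x+y},\qquad r(y)^2=\frac{y(1-q(y))}{q(y)},\qquad \alpha(y,y')=\int\frac{x\,d\mu(x)}{(x+y)(x+y')}.\tag{1.3}$$
Unless $\mu$ is a Dirac mass, $r$ is an increasing diffeomorphism from $(0,\infty)$ onto $(r_-,r_+)$. The limiting law is radial and gives mass $q(y)$ to the disk of radius $r(y)$ [HL]. We write $y(z)=r^{-1}(|z|)$.

Benaych-Georges and Rochet [BR] proved a central limit theorem for $\sum f(\lambda_i)$ when $f$ is analytic near $\overline{\mathbb A}$. Such functions only detect the characteristic polynomial outside the ring. They left general test functions open and suggested that an object related to the Gaussian free field should appear inside the ring. They also asked how the answer depends on the singular values [BR, Sections 1.1 and 2].

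**1.2. Result.** The following theorem answers these questions in the bulk.

**Theorem.** *Let $T$ be deterministic with bounded norm, and let $\mu_N\to\mu$, where $\mu$ is not a Dirac mass. For real $f\in C_c^\infty(\mathbb A)$, the centered sum $\sum f(\lambda_i)$ converges to a Gaussian variable with variance*
$$\frac1{4\pi^2}\iint\Delta f(z)\Delta f(w)\,\mathsf K(z,w)\,dz\,dw,\qquad \mathsf K(z,w)=-\frac12\log|z-w|-\frac14\log\alpha\big(y(z),y(w)\big).\tag{1.4}$$

Thus only the circular averages of the field depend on $\mu$. Section 2 extends this statement to the edges, to mesoscopic scales and to random singular values.

**1.3. Related literature.** Formula (1.1) has been extended to normal matrix models [AHM], to matrices with i.i.d. entries on macroscopic and mesoscopic scales [CES1, CES2], and to their minors [CEK]. Its space-time version is due to Bourgade, Cipolloni and Huang [BCH], whose method is our starting point.

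Among bi-unitarily invariant ensembles, non-analytic statistics have been treated in models with determinantal eigenvalues. Examples are products of Ginibre or truncated unitary matrices [KOV] and the spherical ensemble [Ber, CGX]. In these models the singular values are random and have a very particular law.

For general $T$, convergence of the support was proved in [GZ] and local laws in [BG, BES]. The local law of [BES] bounds bulk fluctuations by $N^\varepsilon$ on scales above $N^{-1/2+\varepsilon}$. To our knowledge, no limiting distribution was known for non-analytic test functions. Fluctuations of singular values and Lyapunov exponents of products of such matrices were obtained in [GS].

## 2. Main results

**2.1. Central limit theorems for eigenvalues.** We consider (1.2) under the following hypothesis.

**Assumption 2.1.** The matrix $T$ is deterministic, $\|T\|\le K$ for a fixed $K$, and $\mu_N$ converges weakly to a measure $\mu$ that is not a Dirac mass.

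Let $L_N(f)=\sum f(\lambda_i)-\mathbb E\sum f(\lambda_i)$, and expand $f(re^{i\varphi})=\sum_kf_k(r)e^{ik\varphi}$. Our class of test functions $\mathcal H$ consists of the bounded continuous real functions with
$$\|f\|_{\mathcal H}^2=\frac1{4\pi}\int_{\mathbb C}\Big(|\nabla f|^2+\frac{|f_0'(|z|)|^2}{|z|^2}\Big)dz<\infty .$$
It contains $C_c^2(\mathbb C)$. Put $\nu=\partial_y\partial_{y'}\log\alpha$ and $s(y)=\frac12r(y)f_0'(r(y))$, and define
$$\mathcal V(f)=\frac1{4\pi}\int_{\mathbb A}|\nabla f|^2+\frac12\sum_{k}|k|\big(|f_k(r_+)|^2+|f_k(r_-)|^2\big)-\iint s(y)s(y')\nu(y,y')\,dy\,dy'.\tag{2.1}$$

A few small singular values can move eigenvalues into the hole of the ring. For test functions that detect this, we use the condition
$$r_-=0\qquad\text{or}\qquad\tfrac1N\operatorname{Tr}T^{-2}\to r_-^{-2}.\tag{2.2}$$

**Theorem 2.2 (Macroscopic CLT).** *Let Assumption 2.1 hold and let $f\in\mathcal H$. Suppose that (2.2) holds or that $f$ is harmonic in $\{|z|<r_-\}$. Then $L_N(f)$ converges in distribution to $\mathcal N(0,\mathcal V(f))$, and $\operatorname{Var}L_N(f)\to\mathcal V(f)$.*

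Joint convergence for several test functions follows by linearity. On smaller scales the dependence on $\mu$ disappears.

**Theorem 2.3 (Mesoscopic CLT).** *Let Assumption 2.1 hold. Fix $z_0\in\mathbb A$ and a real $f\in C_c(\mathbb C)\cap H^1(\mathbb C)$. Let $N^{-1/2}\log N\ll\ell\ll1$ and $f^\ell(z)=f((z-z_0)/\ell)$. Then $L_N(f^\ell)$ converges in distribution to $\mathcal N\big(0,\frac1{4\pi}\int|\nabla f|^2\big)$, and the variances converge.*

**Remark 2.4 (An inequality in every dimension).** If $f\in\mathcal H$ and $f_0=0$, Proposition 3.2 gives
$$\operatorname{Var}\sum f(\lambda_i)\le\frac1{4\pi}\int_{\mathbb C}|\nabla f|^2$$
for every $N$ and every $T$. By conditioning, this holds for every bi-unitarily invariant ensemble. Theorem 2.2 shows that the constant is optimal.

**2.2. Random singular values.** When $T$ is random, its fluctuations add an independent radial term.

**Corollary 2.5.** *Let $T$ be independent of $U,V$, and let Assumption 2.1 hold with $\|T\|\le K$ almost surely and $\mu_N\to\mu$ in probability. Suppose that $\operatorname{Var}G(\sigma)=o(\log^{-2}N)$, uniformly over $1$-Lipschitz functions $G$ of the ordered vector $\sigma\in\mathbb R^N$. For real $f\in C_c^\infty(\mathbb A)$ put*
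$$h_N(x)=\frac1{4\pi}\int\Delta f(z)\log(x+\bar y(z))\,dz,$$
*where $\bar y$ is defined as $y$ with $\mathbb E\mu_N$ in place of $\mu$. Then*
$$L_N(f)=L_N'+\operatorname{Tr}h_N(T^2)-\mathbb E\operatorname{Tr}h_N(T^2)+o_{\mathbb P}(1),$$
*and the conditional law of $L_N'$ given $T$ converges in probability to $\mathcal N(0,\mathcal V(f))$.*

The added term need not restore the Gaussian free field. We illustrate this with sums of Haar unitaries, whose limiting spectrum was found in [BD].

**Corollary 2.6.** *Let $X=U_1+\dots+U_d$ be a sum of $d\ge2$ independent Haar unitary matrices. For real $f\in C_c^\infty(\{0<|z|<\sqrt d\})$, the statistic $L_N(f)$ is asymptotically Gaussian. Its variance is the double integral in (1.4) with*
$$\mathsf K(z,w)=-\frac12\log|z-w|-\frac{d-1}4\log\Big(1-\frac{(d-|z|^2)(d-|w|^2)}{d^2(d-1)^2}\Big).$$

**2.3. Proof ideas.** We take from [BCH] the following principle; see also [HuL] for Hermitian matrices. Run a matrix Brownian motion and regularize the log-determinant along a characteristic. The random part of the drift then cancels to leading order. What remains is a stochastic integral with an almost deterministic bracket, and this gives both Gaussianity and the logarithmic covariance.

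The additive noise of [BCH] would destroy the prescribed singular values. We instead reveal the Haar matrix gradually, as in stochastic localization [Eld], through a Brownian motion on $U(N,N)$. This is the transfer matrix process of disordered wires [MPK]. It has a stationary characteristic, along which the bracket solves a $2\times2$ Riccati equation. The covariance accumulated by time $t$ is logarithmic in $|z-w|^2+1/t$, so the parabolic distance of [BCH] reappears with $1/t$ as the time lag.

This analysis works for $t\ll N/\log^2N$. In [BCH] the remaining scales are handled by relaxation of Dyson Brownian motion at the hard edge. Here we show that the stochastic integral approximates a *conditional expectation* of $L_N(f)$. We then bound $\operatorname{Var}L_N(f)$ from above by the variance of the Gaussian already found. The remainder is orthogonal to the conditional expectation, so it must vanish.

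Both steps use complex unitary invariance. We do not treat Haar orthogonal matrices.

**2.4. Outline.** Section 3 derives the theorems from two propositions. Section 4 proves the dynamical one and then the corollaries. Section 5 proves the variance bounds.

**2.5. Notations.** We write $\operatorname{tr}=\frac1N\operatorname{Tr}$ and $\|A\|_2^2=\operatorname{tr}AA^*$. The norms $\|\cdot\|$ and $\|\cdot\|_{\rm HS}$ are the operator and Hilbert–Schmidt norms. The functions $q_N,r_N,\alpha_N,y_N$ are defined from $\mu_N$, and they converge locally uniformly. Constants $c,C$ do not depend on $N$.

We use coordinates $z=e^{\tau/2+i\varphi}$ and set $\tau_\pm=\log r_\pm^2$ and $a_k(\tau)=f_k(e^{\tau/2})$. Then
$$\frac1{4\pi}\int_{\mathbb C}|\nabla f|^2=\sum_k\mathcal E_k(a_k),\qquad\mathcal E_k(a)=\int\Big(|a'|^2+\frac{k^2}4|a|^2\Big)d\tau,$$
and $s(y)=a_0'(\log r(y)^2)$. We use the Poincaré inequality $\operatorname{Var}G\le\frac CN\mathbb E\|\nabla G\|_{\rm HS}^2$ on products of unitary groups [Mec, Chapter 5].

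## 3. Matching of variances: proof of Theorems 2.2–2.3

For fixed $N$ and $f$, the variable $L_N(f)$ depends continuously on $T$ in $L^2$. After an arbitrarily small perturbation, we may therefore assume that the $\sigma_i$ are positive and distinct.

**3.1. The Gaussian part.** Let $\mathcal D$ be the set of potentials $f=\frac1{2\pi}\log|\cdot|*\psi$, where $\psi\in C_c^\infty(\mathbb A)$ is real and $\int\psi=0$.

**Proposition 3.1.** *Let $f\in\mathcal D$, possibly depending on $N$. Suppose that $\psi=\Delta f$ is bounded in $L^1$ and supported in a fixed compact set $\mathcal K\subset\mathbb A$. Let $1\le t_N=o(N/\log^2N)$. One can realize the spectrum of $X$ on a space with a filtration $(\mathcal F_t)$, and find deterministic functions $c\le k_N(z,w)\le C$ on $\mathcal K^2$, such that the following holds. If*
$$v_N=-\frac1{16\pi^2}\iint\psi(z)\psi(w)\log\Big(\alpha_N(y_N(z),y_N(w))|z-w|^2+\frac{k_N(z,w)}{t_N}\Big)dz\,dw\tag{3.1}$$
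*converges to $v$, then $\mathbb E[L_N(f)\mid\mathcal F_{t_N}]$ converges in distribution to $\mathcal N(0,v)$.*

**3.2. The total variance.** Write $\lambda_j=e^{\tau_j/2+i\varphi_j}$ and $S_k(a)=\sum_ja(\tau_j)e^{ik\varphi_j}$. Rotation invariance and Parseval's identity give
$$\operatorname{Var}L_N(f)=\sum_k\operatorname{Var}S_k(a_k).\tag{3.2}$$

**Proposition 3.2.**

*(i) For $k\ne0$ and $a\in H^1(\mathbb R)$, $\operatorname{Var}S_k(a)\le\mathcal E_k(a)$. For real $a\in H^1_{\rm loc}$, $\operatorname{Var}S_0(a)\le C\int a'^2e^{-\tau}d\tau$.*

*(ii) Suppose that $a$ (if $k\neq0$) or $a'$ (if $k=0$) lies in $C_c^\infty(\tau_+,\infty)$. Then $\operatorname{Var}S_k(a)\to0$. Under (2.2), the same holds for $C_c^\infty(-\infty,\tau_-)$.*

*(iii) If $a$ is real, $a'\in C_c^\infty(\tau_-,\tau_+)$ and $s(y)=a'(\log r(y)^2)$, then*
$$\limsup\operatorname{Var}S_0(a)\le\mathcal E_0(a)-\iint s(y)s(y')\nu(y,y')\,dy\,dy'.$$

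**3.3. Proof of Theorems 2.2–2.3.** We start with an elementary observation. Let $L_N$ be centered with $\limsup\mathbb EL_N^2\le v$, and suppose that a conditional expectation $\widehat L_N$ of $L_N$ converges to $\mathcal N(0,v)$. Fatou's lemma gives $\liminf\mathbb E\widehat L_N^2\ge v$, so
$$\mathbb E(L_N-\widehat L_N)^2=\mathbb EL_N^2-\mathbb E\widehat L_N^2\to0.\tag{3.3}$$
Hence $L_N$ converges to $\mathcal N(0,v)$, and $\mathbb EL_N^2\to v$.

*Potentials.* Fix $f\in\mathcal D$ and take $t_N=\sqrt N$. The image of $\psi\,dz$ under $z\mapsto y(z)$ is $4\pi\,ds(y)$. Dominated convergence, (1.1) and integration by parts give
$$v_N\to\frac1{4\pi}\int_{\mathbb C}|\nabla f|^2-\iint s(y)s(y')\nu(y,y')\,dy\,dy'.$$
This equals $\mathcal V(f)$: since $f$ is bounded and harmonic off $\mathbb A$, its energy there is the middle term of (2.1). By (3.2) and Proposition 3.2 (i), (iii), we have $\limsup\operatorname{Var}L_N(f)\le\mathcal V(f)$. Now (3.3) proves Theorem 2.2 for $f$.

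*General test functions.* Let $\mathcal O_+$ and $\mathcal O_-$ be the real finite sums of modes $a(\tau)e^{ik\varphi}$ of the two types in Proposition 3.2 (ii). We claim that $\mathcal D+\mathcal O_++\mathcal O_-$ is dense in $\mathcal H$, and that $\mathcal O_-$ is not needed for functions harmonic in the hole. It suffices to check this mode by mode.

For $k=0$, approximate $a_0'$ in $L^2((1+e^{-\tau})d\tau)$ by smooth functions with compact support avoiding $\tau_\pm$. If $f$ is harmonic in the hole, then $a_0'=0$ there.

For $k\ne0$, the functions $(k^2/4-\partial^2)^{-1}\chi$ with $\chi\in C_c^\infty(\tau_-,\tau_+)$ are modes of elements of $\mathcal D$. Their $\mathcal E_k$-orthogonal complement in $H^1(\mathbb R)$ consists of the functions vanishing on $(\tau_-,\tau_+)$. This complement is the orthogonal sum of the closures of $C_c^\infty(\tau_+,\infty)$ and $C_c^\infty(-\infty,\tau_-)$. Harmonicity in the hole implies orthogonality to the second space. The claim follows.

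Elements of $\mathcal O_\pm$ do not change $\mathcal V$, and their statistics are negligible by Proposition 3.2 (ii). Proposition 3.2 (i) gives $\operatorname{Var}L_N(f)\le C\|f\|_{\mathcal H}^2$, and $\mathcal V$ is continuous on $\mathcal H$ by Appendix A. Theorem 2.2 follows by approximation.

*Mesoscopic scales.* For large $N$ we have $\|f^\ell\|_{\mathcal H}^2\le C\int|\nabla f|^2$, so we may take $f\in C_c^\infty$. The radial mode of $f^\ell$ has a bounded derivative, supported in an interval of length $O(\ell)$. Proposition 3.2 (i) therefore gives
$$\operatorname{Var}L_N(f^\ell)\le\frac1{4\pi}\int|\nabla f|^2+O(\ell).$$
Choose $\ell^{-2}\ll t_N\ll N/\log^2N$ and rescale the variables in (3.1). On the support of $f^\ell$, the factor $\alpha_N$ converges uniformly to a positive constant. Constants integrate to zero against $\psi$, so $v_N\to\frac1{4\pi}\int|\nabla f|^2$. We conclude by (3.3). ∎

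## 4. The log-determinant along the dynamics

The spectrum of (1.2) has the same law as that of $V^*T$, for a single Haar matrix $V$. We work with this realization, for which $|\det(V^*T-z)|=|\det(T-zV)|$.

**4.1. A Brownian construction of the Haar measure.** Let $B$ be an $N\times N$ matrix of independent complex Brownian motions with $\mathbb E|B_{ij}(t)|^2=t/N$, and let $(\mathcal F_t)$ be its filtration. Set
$$\Xi=\begin{pmatrix}0&B\\B^*&0\end{pmatrix},\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad dg=g\,d\Xi+\tfrac12g\,dt,\qquad g_0=1.$$
For a $2\times2$ block matrix $A$, the Itô rule is
$$d\Xi\,A\,d\Xi=\mathcal S[A]\,dt,\qquad\mathcal S[A]=\operatorname{diag}(\operatorname{tr}A_{22},\operatorname{tr}A_{11}).$$
It gives $gJg^*=J$, that is, $g\in U(N,N)$. This group acts on the closed unit ball of matrices by $g\cdot U=(g_{21}+g_{22}U)(g_{11}+g_{12}U)^{-1}$, and it acts on $U(N)$ by diffeomorphisms.

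For an $N\times2N$ matrix $M=[M_1,M_2]$ of rank $N$ and a Haar matrix $U$, define
$$\Phi(M)=\mathbb E\log|\det(M_1+M_2U)|.$$
The determinant is real analytic in $U$, and it is not identically zero by (4.5) below. Its logarithm is therefore integrable.

**Lemma 4.1.** *The process $Z_t=g_t\cdot0$ converges almost surely to a Haar unitary matrix $V$, and $g_{11}(t)^{-1}\to0$. Moreover,*
$$\mathbb E\big[\log|\det(M_1+M_2V)|\,\big|\,\mathcal F_t\big]=\Phi(Mg_t)-\log|\det g_{11}(t)|.\tag{4.1}$$
*Both $\log|\det g_{11}(t)|-Nt/2$ and $\Phi(Mg_t)-Nt/2$ are martingales. The function $g\mapsto\Phi(Mg)$ is smooth on $U(N,N)$.*

*Proof.* The group relations give
$$1-Z^*Z=(g_{11}g_{11}^*)^{-1},\qquad1-ZZ^*=(g_{22}g_{22}^*)^{-1},\qquad\|g_{11}^{-1}g_{12}\|<1.$$
The blocks $g_{11},g_{21}$ are driven by $dB^*$ alone, so holomorphic functions of them have no Itô correction. Hence
$$dZ=(g_{22}^*)^{-1}dB^*g_{11}^{-1},\qquad d\log\det g_{11}=\operatorname{Tr}(g_{11}^{-1}g_{12}\,dB^*)+\tfrac N2dt.$$
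Thus $Z$ is a bounded martingale, and it converges. The drift of $\operatorname{tr}Z^*Z$ is $(1-\operatorname{tr}Z^*Z)^2$. It is integrable on $[0,\infty)$, so the limit $V$ is unitary and $g_{11}^{-1}\to0$. For a fixed unitary $O$, replacing $B$ by $BO^*$ replaces $Z$ by $OZ$. Hence $V$ is Haar.

Since $g$ has independent stationary multiplicative increments, $V=g_t\cdot U$ with $U$ Haar and independent of $\mathcal F_t$. Averaging over the phase of $U$ gives $\mathbb E_U\log|\det(g_{11}+g_{12}U)|=\log|\det g_{11}|$. This proves (4.1) and the martingale statements.

Finally, $\Phi(Mg)-\log|\det g_{11}|$ is the integral of a fixed integrable function against the density of $g\cdot U$. That density is smooth in all variables. ∎

**4.2. Stationary characteristics and consequences.** For $\theta\in[0,1]$ let $D=\operatorname{diag}(\theta,1-\theta)$ and
$$\Psi_\theta(M)=\tfrac12\log\det(MDM^*),\qquad\Psi=\max_\theta\Psi_\theta.$$
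Our regularized log-determinant is $\Psi_\theta(Mg_t)$. Fix $\theta\in(0,1)$ and write
$$M_t=Mg_t,\qquad S=M_tDM_t^*,\qquad\Gamma=M_t^*S^{-1}M_t,\qquad\Lambda=1-\Gamma.$$
The matrix $D^{1/2}\Gamma D^{1/2}$ is an orthogonal projection of rank $N$. Therefore $\|\Gamma\|\le1/\min(\theta,1-\theta)$, and there is a real process $m$ such that
$$\operatorname{tr}\Lambda_{11}=(1-\theta)m,\qquad\operatorname{tr}\Lambda_{22}=-\theta m,\qquad\theta\Lambda_{11}^2+(1-\theta)\Lambda_{12}\Lambda_{21}=1-\theta-(1-2\theta)\Lambda_{11}.\tag{4.2}$$
The last identity is a block of $\Gamma D\Gamma=\Gamma$. Note that $m=-\frac2N\partial_\theta\Psi_\theta(M_t)$.

Since $\Xi D+D\Xi=\Xi$ and $\mathcal S[D]=1-D$, Itô's formula gives $dS=M_t(d\Xi+dt)M_t^*$. Consequently,
$$d(S^{-1})=-S^{-1}M_t(d\Xi+\mathcal S[\Lambda]dt)M_t^*S^{-1},\qquad d\log\det S=\operatorname{Tr}(\Gamma\,d\Xi)+\operatorname{Tr}\big(\Gamma-\tfrac12\Gamma\mathcal S[\Gamma]\big)dt.$$
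In terms of $\Lambda$, we obtain
$$d\Psi_\theta(M_t)=d\mathcal M_t+\tfrac N2\big(1+\theta(1-\theta)m^2\big)dt,\qquad\mathcal M_t=-\tfrac12\int_0^t\operatorname{Tr}(\Lambda\,d\Xi),\tag{4.3}$$
$$d\Lambda=\Lambda\,d\Xi\,\Lambda-d\Xi-\Lambda\,dt+\Lambda\mathcal S[\Lambda]\Lambda\,dt.\tag{4.4}$$
Equation (4.3) is a stochastic Hamilton–Jacobi equation in $(t,\theta)$. Its nonlinearity is quadratic in $\partial_\theta\Psi_\theta$, so the characteristic through the maximizer does not move.

**Lemma 4.2.** *For every $M$ of rank $N$, we have $\Psi(M)\le\Phi(M)\le\Psi(M)+\frac12\log(N+1)$.*

*Proof.* The upper bound follows from Jensen's inequality and a formula of Fyodorov and Khoruzhenko [FK]:
$$\mathbb E|\det(M_1+M_2U)|^2=(N+1)\int_0^1\det\big(\theta M_1M_1^*+(1-\theta)M_2M_2^*\big)d\theta.\tag{4.5}$$
To check it, reduce to $M_2=1$ and expand in exterior powers. By Schur orthogonality, both sides equal $\sum_ke_k(M_1M_1^*)/\binom Nk$, where $e_k$ is the $k$-th elementary symmetric polynomial.

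For the lower bound, fix $\theta\in(0,1)$. By (4.3) and Lemma 4.1,
$$\Psi_\theta(M)\le\tfrac12\,\mathbb E\log\frac{\det S}{\det(g_{11}g_{11}^*)}.$$
Write $D=\operatorname{diag}(1,0)-(1-\theta)J$ and $G=M_1+M_2Z_t$. Then $S=Gg_{11}g_{11}^*G^*-(1-\theta)MJM^*$. Since $G$ is bounded and $g_{11}g_{11}^*\ge1$, the ratio of determinants is bounded above uniformly in $t$. Since $g_{11}^{-1}\to0$, it converges almost surely to $|\det(M_1+M_2V)|^2$. The reverse Fatou lemma gives $\Psi_\theta(M)\le\Phi(M)$. ∎

**4.3. Comparison of the two martingales.** Fix $\kappa>0$ and $\theta\in[\kappa,1-\kappa]$, and let $u=\Phi-\Psi_\theta\ge0$. Constants may now depend on $\kappa$.

When both blocks of $M$ are invertible, $u$ depends only on the singular values $c_i=e^{\xi_i/2}$ of $M_2^{-1}M_1$. We write $\Phi(\xi)$ and $\Psi_\theta(\xi)$ for the values at $[\operatorname{diag}(c_i),1]$. In particular,
$$\Psi_\theta(\xi)=\tfrac12\sum_i\log(\theta e^{\xi_i}+1-\theta).$$
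The function $\Phi(\xi)$ is convex, because it is plurisubharmonic in $\xi\in\mathbb C^N$ and independent of $\operatorname{Im}\xi$. Appendix B shows that it is differentiable at every $\xi\ne0$, and that
$$|\partial_iu|\le Le^{-|\xi_i|},\qquad L=C_0(\log N+u)\ge1.\tag{4.6}$$
Convexity upgrades this to a weighted $\ell^2$ bound. Put
$$n(\xi)=\sum_i\tanh^2(\xi_i/2),\qquad w_i=\max\big(|\tanh(\xi_i/2)|,\sqrt{n/N}\big).$$

**Lemma 4.3.** *For $\xi\ne0$,*
$$I:=\sum_iw_i^2e^{|\xi_i|}(\partial_iu)^2\le C(\log N+u)^2.$$

*Proof.* We have $-\partial_\theta^2\Psi_\theta\ge n/2$ on $[0,1]$, and $-\partial_\theta^2\Psi_\theta\le Cn$ on $[\kappa/2,1-\kappa/2]$. Hence, with $\gamma=|\partial_\theta\Psi_\theta|$,
$$\Psi-\Psi_\theta\asymp\min(\gamma^2/n,\gamma).\tag{4.7}$$
Let $|\delta_i|\le w_i$. Then $|\delta|^2\le2n$, and $\tanh(\cdot/2)$ is $\frac12$-Lipschitz, so $n(\xi+\delta)\asymp n(\xi)$.

Both $\partial_i^2\Psi_\theta$ and $\partial_i\partial_\theta\Psi_\theta$ are $O(e^{-|\xi_i|})$. Apply (4.7) at $\xi$ and at $\xi+\delta$, and use $\Psi-\Psi_\theta\le u$ at $\xi$. This gives
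$$(\Psi-\Psi_\theta)(\xi+\delta)\le Cu+\frac Cn\Big(\sum e^{-|\xi_i|}|\delta_i|\Big)^2\le Cu+C\sum\frac{e^{-|\xi_i|}\delta_i^2}{w_i^2}.$$
By convexity and Lemma 4.2,
$$\nabla\Phi(\xi)\cdot\delta\le\Psi(\xi+\delta)-\Psi_\theta(\xi)+\tfrac12\log(N+1).$$
Expanding $\Psi_\theta$ to second order, we obtain
$$\nabla u\cdot\delta\le CL+C\sum e^{-|\xi_i|}\delta_i^2/w_i^2.$$
Choose $\delta_i=\varepsilon w_i^2e^{|\xi_i|}\partial_iu/L$, which is allowed by (4.6). Then $\varepsilon I/L\le CL+C\varepsilon^2I/L^2$. A small fixed $\varepsilon$ gives $I\le CL^2$. ∎

From now on, let $z\in\mathcal K$, $M=[T,-z]$ and $\theta=1-q_N(y_N(z))$. By (1.3), $(1-\theta)|z|^2=\theta y_N(z)$. At time $0$ we therefore have
$$S=\theta(T^2+y_N(z)),\qquad\operatorname{tr}T^2S^{-1}=|z|^2\operatorname{tr}S^{-1}=1,\qquad m=0.\tag{4.8}$$
Thus $\theta$ maximizes the concave function $\Psi_\theta(M)$. It stays in $[\kappa,1-\kappa]$ for some $\kappa=\kappa(\mathcal K,\mu)>0$.

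**Lemma 4.4.** *For $t\le N$, we have $\Phi(Mg_t)=\Phi(M)+Nt/2+\mathcal M_t+\mathcal R_t$, where $\mathbb E\mathcal R_t^2\le Ct\log^2N/N$.*

*Proof.* By Lemma 4.1 and (4.3), $\mathcal R$ is the martingale part of $u(Mg_t)$, and the drift of $u(Mg_t)$ is nonpositive. With Lemma 4.2, this gives
$$0\le u(Mg_t)\le\tfrac12\log(N+1)+\mathcal R_t.$$

We bound the derivative of $u(Mg)$ in the direction $g\left(\begin{smallmatrix}0&H\\H^*&0\end{smallmatrix}\right)$. Write $Mg=[M_1',M_2']$, and suppose first that both blocks are invertible. Then $\xi\neq0$, because $MgJg^*M^*=T^2-|z|^2\ne0$.

The matrix $A=M_2'^{-1}M_1'$ has derivative $H^*-AHA$. Label its singular values analytically along this direction, with left and right singular vectors $l_i,v_i$. Then
$$\dot\xi_i=2(c_i^{-1}-c_i)\operatorname{Re}(v_i^*Hl_i).$$
Since $(c_i^{-1}-c_i)^2\le4w_i^2e^{|\xi_i|}$, Lemma 4.3 gives
$$|\dot u|\le C(\log N+u)\|H\|_{\rm HS}.$$

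The determinants of the two blocks are real analytic on the connected group $U(N,N)$ and nonzero at $g=1$. The bound thus holds on a dense set, and by smoothness it holds everywhere. Therefore $d\langle\mathcal R\rangle_t\le\frac CN(\log^2N+\mathcal R_t^2)\,dt$. Grönwall's lemma completes the proof. ∎

**4.4. The Riccati equation for the bracket.** Let $z,w\in\mathcal K$, and mark the quantities attached to $w$ with a prime. Define the $2\times2$ matrices
$$Q_{ab}=\operatorname{tr}(\Lambda_{ab}\Lambda'_{ba}),\qquad\mathsf F=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad W=W(z,w)=1-Q\mathsf F.$$
Then
$$d\langle\mathcal M,\mathcal M'\rangle=\tfrac14(Q_{12}+Q_{21})\,dt=\tfrac14(2-\operatorname{Tr}W)\,dt.\tag{4.9}$$

We first compute $W_0$. At time $0$, let
$$\beta=\operatorname{tr}T^2S^{-1}S'^{-1}=\frac{\alpha_N(y_N(z),y_N(w))}{\theta\theta'}.$$
Then $Q_{12}=\overline{Q_{21}}=z\bar w\beta$. Inserting $S'S'^{-1}$ in the two traces of (4.8) gives
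$$\theta'Q_{11}=(1-\theta')(1-|w|^2\beta),\qquad(1-\theta')Q_{22}=\theta'(1-|z|^2\beta).$$
For $w=z$ we have $Q_{11}=\operatorname{tr}(1-T^2S^{-1})^2\ge c$, because $\mu$ is not a Dirac mass. Hence $|z|^2\beta(z,z)\le1-c$. By Cauchy–Schwarz, $|zw|\beta(z,w)\le1-c$ for all pairs. It follows that
$$\det W_0=\beta|z-w|^2,\qquad c\le\operatorname{Tr}W_0\le C.\tag{4.10}$$

The solution of $\dot{\mathsf W}=-\mathsf W^2$ started at $W_0$ is
$$\mathsf W_t=W_0(1+tW_0)^{-1}=\frac{W_0+t\det W_0}{1+t\operatorname{Tr}W_0+t^2\det W_0}.$$
By (4.10), $\|\mathsf W_t\|\le C/(1+t)$.

**Lemma 4.5.** *Uniformly in $z,w\in\mathcal K$,*
$$\mathbb E\Big|\int_0^{t_N}\operatorname{Tr}W_t\,dt-\log\det(1+t_NW_0)\Big|\to0.$$

*Proof.* Let $\Delta=\|W(z,z)\|+\|W(w,w)\|+\|W(z,w)\|$ and $\bar m=|m|+|m'|$.

*Step 1: $\Lambda$ and $\Lambda'$ are close to a common reflection.* The quantities $\|\Lambda_{aa}\|_2^2$, $\|\Lambda'_{aa}\|_2^2$ and $\|\Lambda_{12}-\Lambda_{12}'\|_2^2$ are linear combinations of entries of the three matrices $W$. They are therefore $O(\Delta)$. By (4.2), $\|1-\Lambda_{12}\Lambda_{21}\|_2\le C\|\Lambda_{11}\|_2$.

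Let $O$ be a unitary polar factor of $\Lambda_{12}$, and let $\Lambda^0=\left(\begin{smallmatrix}0&O\\O^*&0\end{smallmatrix}\right)$. Every block of $\Lambda-\Lambda^0$ and of $\Lambda'-\Lambda^0$ then has $\|\cdot\|_2$-norm at most $C\sqrt\Delta$.

*Step 2: the drifts.* From (4.4) and (4.2),
$$dm=d(\text{martingale})-\frac{2\theta}{1-\theta}\|\Lambda_{11}\|_2^2\,m\,dt-(1-2\theta)m^2dt.\tag{4.11}$$
The drift of $Q_{ab}$ has three parts.

- The terms $-\Lambda$ and $-\Lambda'$ in (4.4) contribute $-2Q_{ab}$.
- The cross-variation contributes $(Q\mathsf FQ+\mathsf F)_{ab}+O(\bar m^2)$.
- The terms with $\mathcal S$ contribute $O(\bar m)$ times traces of the form $\operatorname{tr}(\Lambda_{ac}\Lambda_{cb}\Lambda'_{ba})$, or the same with $\Lambda,\Lambda'$ exchanged.

Each of these cubic traces contains either three diagonal blocks or exactly one. In the second case, the product of the two other blocks is within $C\sqrt\Delta$ of the identity. By Step 1, the trace is $O(\bar m+\Delta)$ in both cases. Thus
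$$dW=d(\text{martingale})-W^2dt+O(\bar m^2+\bar m\Delta)\,dt.\tag{4.12}$$

*Step 3: the noise.* The martingales in (4.11)–(4.12) have the form $\operatorname{tr}(A\,dB)+\operatorname{tr}(A'dB^*)$, where $A,A'$ are polynomials in the blocks of $\Lambda,\Lambda'$. These polynomials vanish at $\Lambda=\Lambda'=\Lambda^0$. Indeed, $\Lambda^0d\Xi\Lambda^0-d\Xi$ has zero diagonal blocks, which settles $m$, $Q_{11}$ and $Q_{22}$. For $Q_{12}$, and likewise $Q_{21}$, we have
$$\operatorname{tr}\big((O\,dB^*O-dB)O^*\big)+\operatorname{tr}\big(O(O^*dB\,O^*-dB^*)\big)=0.$$
All blocks have bounded operator norm. By Step 1, the brackets therefore grow at rate at most $C\Delta/N^2$.

*Step 4: stability.* For a large constant $A_0$, set
$$\varepsilon_1=\frac{A_0\log N}N,\qquad\varepsilon_2=\frac{A_0^2\log^2N}N,$$
so that $t_N\varepsilon_2\to0$. Stop at $t_N$, or earlier if $\bar m$ reaches $\varepsilon_1$ or if $\|W-\mathsf W\|$ reaches $\varepsilon_2$ for one of the three pairs.

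Before stopping, $\Delta\le C/(1+t)$, with $C$ independent of $A_0$ for large $N$. All brackets are then at most $C\log N/N^2$. By the exponential martingale inequality, with probability at least $1-N^{-2}$ all the stopped martingales stay below $\sqrt{A_0}\log N/N$. We work on this event.

The linear term in (4.11) is a damping term. Variation of constants and integration by parts give
$$\bar m\le C\sqrt{A_0}\,\frac{\log N}N+Ct_N\varepsilon_1^2<\varepsilon_1.$$

The difference $E=W-\mathsf W$ solves $dE=-(\mathsf WE+E\mathsf W)dt+d\mathcal Y$, where $\mathcal Y$ collects the martingale, the error in (4.12) and $-\int E^2$. Hence
$$E_t=\int_0^t\Pi_{s,t}\,d\mathcal Y_s\,\Pi_{s,t},\qquad\Pi_{s,t}=(1+sW_0)(1+tW_0)^{-1}=1-(t-s)\mathsf W_t.$$
The propagator $\Pi_{s,t}$ is bounded and has bounded total variation in $s\in[0,t]$. Integrating by parts,
$$\|E_t\|\le C\sup_{s\le t}\|\mathcal Y_s\|\le C\big(\varepsilon_1\log N+t_N\varepsilon_2^2\big)<\varepsilon_2$$
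when $A_0$ and then $N$ are large.

So on our event the process runs until $t_N$. Off the event, $W$ is still bounded. Since $\int_0^t\operatorname{Tr}\mathsf W=\log\det(1+tW_0)$, the expectation in the lemma is at most $Ct_N(\varepsilon_2+N^{-2})$, which tends to $0$. ∎

**4.5. Proof of Proposition 3.1.** We have
$$\sum f(\lambda_i)=\frac1{2\pi}\int\psi(z)\log|\det(T-zV)|\,dz.$$
Terms independent of $z$ integrate to zero against $\psi$. By (4.1) and Lemma 4.4,
$$\mathbb E[L_N(f)\mid\mathcal F_{t_N}]=\frac1{2\pi}\int\psi(z)\mathcal M_{t_N}(z)\,dz+o_{L^2}(1).$$
The integral is the terminal value of a continuous martingale. By (4.9) and Lemma 4.5, its bracket is
$$-\frac1{16\pi^2}\iint\psi(z)\psi(w)\log\det(1+t_NW_0)\,dz\,dw+o_{L^1}(1).$$
Put $k_N=\theta\theta'(\operatorname{Tr}W_0+1/t_N)$. By (4.10), the logarithm here differs from the one in (3.1) by $2\log t_N-\log\theta-\log\theta'$, which integrates to zero. The bracket thus converges to $v$ in probability. The Dambis–Dubins–Schwarz theorem gives the claim. ∎

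**4.6. Proof of Corollary 2.5.** Let $L_N'=L_N(f)-\mathbb E[L_N(f)\mid T]$. Its conditional law converges by Theorem 2.2, applied along subsequences on which $\mu_N\to\mu$ almost surely. It remains to study
$$\mathbb E\Big[\sum f(\lambda_i)\,\Big|\,T\Big]=\frac1{2\pi}\int\Delta f(z)\,\Phi([T,-z])\,dz.$$
Let $\bar\theta$ be the value of $\theta$ computed from $\mathbb E\mu_N$, and write
$$\Phi=\Psi_{\bar\theta}+(\Psi-\Psi_{\bar\theta})+(\Phi-\Psi).$$
The first term produces $\operatorname{Tr}h_N(T^2)$ plus a constant. We show that the other two are deterministic up to $o_{L^1}(1)$, uniformly in $z\in\operatorname{supp}f$.

Let $\mathcal G$ be the set of ordered $\sigma\in[0,K]^N$ whose empirical measure is within a small fixed $2$-Wasserstein distance of its limit. This set is convex. The distance is $N^{-1/2}$-Lipschitz in $\sigma$ and its mean tends to zero, so $\mathbb P(\mathcal G^c)=o(1/N)$. On $\mathcal G$ we have $n\ge cN$, and the maximizer $\theta$ stays away from $0$ and $1$.

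The derivative $\partial_\theta\Psi_{\bar\theta}$ is centered, $C\sqrt N$-Lipschitz in $\sigma$, and bounded by $CN$. By (4.7), $\mathbb E(\Psi-\Psi_{\bar\theta})\to0$.

Next, $\Phi-\Psi$ takes values in $[0,\log N]$. Lemma 4.3, applied at the maximizer, shows that it is $C\log N$-Lipschitz in $\sigma$ on $\mathcal G$. Extend it from $\mathcal G$ with the same Lipschitz constant and range. The extension has variance $o(1)$, and the change on $\mathcal G^c$ is negligible. ∎

**4.7. Proof of Corollary 2.6.** The matrix $X$ is bi-unitarily invariant, with $\|X\|\le d$. Its singular value vector is $\sqrt d$-Lipschitz in $(U_i)$, so $\operatorname{Var}G(\sigma)\le C/N$.

Let $A_n$ be the sum of $\operatorname{Tr}(U_{i_1}^*U_{i_2}\cdots U_{i_{2n-1}}^*U_{i_{2n}})$ over sequences in which cyclically adjacent indices differ. There are $b_n=(d-1)^{2n}+d-1$ such sequences. We use two known results.

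First, for small $\eta$ and $y=(1-(d-1)\eta)^2/\eta$, the Ihara–Bass formula [Bas] for two vertices joined by $d$ edges reads
$$\operatorname{Tr}\log(T^2+y)=-N\log\eta-N(d-2)\log(1+\eta)-\sum_{n\ge1}\frac{(-\eta)^n}nA_n.\tag{4.13}$$
Second, traces of nontrivial cyclically reduced words in independent Haar unitaries converge in moments to a centered Gaussian family [MSS]. The covariance of the trace of one word with the conjugate trace of another is the number of rotations taking the first word to the second. Hence the $A_n$ converge to independent real Gaussians with variances $nb_n$.

Dividing (4.13) by $N$ identifies $\mu$. Differentiation and analytic continuation give, for $0<\eta<1/(d-1)$,
$$q=\frac{1-(d-1)\eta}{1+\eta},\qquad r^2=d(1-(d-1)\eta),\qquad\alpha=\frac{d\,\eta\eta'}{(1+\eta)(1+\eta')(1-(d-1)^2\eta\eta')}.$$

The centered left side of (4.13) is analytic in $y$ on the Riemann sphere minus $[-d^2,0]$. Its variance is locally bounded by the Poincaré inequality, so it is tight as an analytic function. Its Taylor coefficients at $\eta=0$ converge. It therefore converges to a Gaussian field with covariance
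$$\sum_n\frac{b_n}n(\eta\eta')^n=-\log(1-(d-1)^2\eta\eta')-(d-1)\log(1-\eta\eta').$$
By Corollary 2.5, one quarter of this is added to the kernel (1.4). The first logarithm cancels $-\frac14\log\alpha$ up to functions of one variable. Substituting $\eta=(d-|z|^2)/(d(d-1))$ gives the result. ∎

## 5. Variance bounds

This section proves Proposition 3.2.

**5.1. Eigenvalues and Cholesky pivots.** Write $V^*T^2V=R^*R$, where $R$ is upper triangular with positive diagonal, and let $Y_j=\log R_{jj}^2$. The next lemma rests on the form of the eigenvalue density found by Kieburg and Kösters [KK]. Part (a) extends Kostlan's theorem [Kos].

**Lemma 5.1.** *Let $k\ge1$ and $\delta_j=k(Y_j-Y_{j+k})/2$. Let $a$ and $\Theta$ be continuous.*

*(a) The multisets $\{\tau_j\}$ and $\{Y_j\}$ have the same law.*

*(b) For $j\le N-k$, $\ \mathbb E[(\Theta(Y_j)-\Theta(Y_{j+k}))\tanh\delta_j]=\mathbb E[\Theta(Y_j)-\Theta(Y_{j+k})]$.*

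*(c) We have*
$$\mathbb E|S_k(a)|^2=\sum_{j=1}^N\mathbb E|a(Y_j)|^2-\sum_{j=1}^{N-k}\mathbb E\,\frac{\operatorname{Re}\,a(Y_j)\overline{a(Y_{j+k})}}{\cosh\delta_j}.$$

*Proof.* These identities survive weak limits in which the singular values stay in a compact subset of $(0,\infty)$. We may therefore assume that $X$ has a bi-unitarily invariant density.

Let $H(z)$ be the integral of this density over the upper triangular matrices with diagonal $z$. By invariance, $H$ depends only on the $|z_j|$. The Schur decomposition shows that the randomly ordered eigenvalues have density proportional to $\prod_{i<j}|z_i-z_j|^2H(z)$. In particular $H$ is symmetric.

The QR decomposition has Jacobian $\prod R_{jj}^{2(N-j)+1}$. So there is a symmetric measure $\mathfrak m$ on $\mathbb R^N$ such that $Y$ and $\lambda$ have the respective laws
$$e^{\sum(N-j)\tau_j}\,\mathfrak m(d\tau),\qquad\frac1{N!}\prod_{i<j}|z_i-z_j|^2\,\mathfrak m(d\tau)\prod_j\frac{d\varphi_j}{2\pi}.$$

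For symmetric observables, the factor $\frac1{N!}\prod|z_i-z_j|^2$ can be replaced by
$$\sum_{p}\operatorname{sgn}(p)\prod_jz_j^{N-j}\,\bar z_j^{\,N-p(j)},$$
where $p$ runs over permutations. If the observable does not depend on the angles, only $p=\mathrm{id}$ survives the angular integration. This gives (a) and the first sum in (c).

A term $a(\tau_l)\overline{a(\tau_j)}e^{ik(\varphi_l-\varphi_j)}$ with $l\ne j$ survives only when $l=j+k$ and $p$ is the transposition of $j$ and $l$. It contributes $-\mathbb E[a(Y_{j+k})\overline{a(Y_j)}e^{-\delta_j}]$.

The law of $Y$ weighted by $e^{-\delta_j}$ is invariant under the exchange of $Y_j$ and $Y_{j+k}$. Symmetrizing with respect to this exchange gives (b) and (c). ∎

**5.2. Angular modes.** We prove the first bound in Proposition 3.2 (i). By conjugation, assume $k\ge1$. Let
$$\Theta(\tau)=\int_{-\infty}^\tau\Big(|a'|^2+\frac{k^2}4|a|^2\Big).$$
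For real $x,x'$ and $\delta=k(x-x')/2$, we have
$$\frac{|a(x)|^2+|a(x')|^2}2-\frac{\operatorname{Re}\,a(x)\overline{a(x')}}{\cosh\delta}\le\frac{\tanh\delta}k\big(\Theta(x)-\Theta(x')\big).\tag{5.1}$$
Indeed, for given boundary values the energy is minimized by the solution of $a''=k^2a/4$, and this solution gives equality. The inequality extends to infinite $x$ or $x'$, with $a(\pm\infty)=0$.

Set $Y_j=+\infty$ for $j\le0$ and $Y_j=-\infty$ for $j>N$. By Lemma 5.1 (c), $\mathbb E|S_k(a)|^2$ is the sum over $1-k\le j\le N$ of the expected left side of (5.1) at $(Y_j,Y_{j+k})$. Lemma 5.1 (b) removes the factor $\tanh\delta_j$, and the sum telescopes:
$$\mathbb E|S_k(a)|^2\le\frac1k\sum_{j=1-k}^N\mathbb E[\Theta(Y_j)-\Theta(Y_{j+k})]=\Theta(\infty)=\mathcal E_k(a).\tag{5.2}$$

**5.3. A Poincaré inequality for the pivots.** Define
$$\omega_j(\tau)=\mathbb P(Y_j>\tau)-\mathbb P(Y_{j+1}>\tau),\qquad1\le j<N.$$

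**Lemma 5.2.** *We have $\omega_j\ge0$. For real $h_1,\dots,h_N\in H^1_{\rm loc}(\mathbb R)$,*
$$\operatorname{Var}\sum_jh_j(Y_j)\le C\sum_{j<N}\int\big(h_j'^2+h_{j+1}'^2\big)e^{-\tau}\omega_j\,d\tau.\tag{5.3}$$

*Proof.* Let $\widehat R$ be the diagonal block of $R$ with indices $j,j+1$. The law of $\widehat R^*\widehat R$ is invariant under conjugation by $U(2)$. Condition on its eigenvalues $x_1>x_2$; the case of equality is trivial.

Then $R_{jj}^2$ is uniform on $[x_2,x_1]$, and $R_{j+1,j+1}^2=x_1x_2/R_{jj}^2$. Put $\phi(x)=(x_1+x_2-x-x_1x_2/x)_+$. Taking the trace gives
$$|R_{j,j+1}|^2=\phi(R_{jj}^2)=\phi(R_{j+1,j+1}^2).$$
The conditional version of $\omega_j(\log x)$ equals $\phi(x)/(x_1-x_2)$. Hence $\omega_j\ge0$, and for $\chi\ge0$,
$$\mathbb E\Big[\chi(Y_j)\frac{|R_{j,j+1}|^2}{R_{jj}^2}\Big]=\int\chi\,\omega_j\,d\tau,\qquad\mathbb E\big[\chi(Y_{j+1})|(R^{-1})_{j,j+1}|^2\big]=\int\chi\,e^{-\tau}\omega_j\,d\tau.\tag{5.4}$$

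By approximation, we may take the $h_j$ smooth. Along $Ve^{\varepsilon\Omega}$ with $\Omega^*=-\Omega$, we have $\dot Y_j=2\operatorname{Re}(R\Omega R^{-1})_{jj}$. Let $\mathsf h=\operatorname{diag}(h_j'(Y_j))$. Since $\operatorname{Re}\operatorname{Tr}(\mathsf h\Omega)=0$, the gradient of $\sum h_j(Y_j)$ has norm at most $2\|R^{-1}\mathsf hR-\mathsf h\|_{\rm HS}$.

If $R_0$ denotes the diagonal part of $R$, then
$$R^{-1}\mathsf hR-\mathsf h=(R^{-1}-R_0^{-1})\mathsf hR+R_0^{-1}\mathsf h(R-R_0).$$
The squared norm of the gradient is therefore at most
$$8\sum_jh_j'(Y_j)^2\Big(K^2\sum_{i<j}|(R^{-1})_{ij}|^2+\sum_{l>j}\frac{|R_{jl}|^2}{R_{jj}^2}\Big).$$
Permuting the first $j-1$ columns of $V$ fixes $Y_j$ and permutes the terms of the first inner sum. Permuting the last $N-j$ columns does the same for the second. Every term is thus computed by (5.4).

Each inner sum has at most $N$ terms, and $\omega_j$ vanishes where $e^\tau>K^2$. The Poincaré inequality on $U(N)$ now gives (5.3). ∎

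We have $\sum_j\omega_j(\tau)=\mathbb P(Y_1>\tau)-\mathbb P(Y_N>\tau)\le1$. With Lemma 5.1 (a), this completes the proof of Proposition 3.2 (i).

**5.4. Proof of Proposition 3.2 (ii).** Let $v_1$ and $v_N$ be the first and last columns of $V$. Then $e^{Y_1}=v_1^*T^2v_1\to r_+^2$ in probability, and $e^{-Y_N}=v_N^*T^{-2}v_N$.

Suppose that $r_->0$ and (2.2) holds. For each $\varepsilon>0$, the form $v_N^*(T^2+\varepsilon)^{-1}v_N$ converges in probability to $\int(x+\varepsilon)^{-1}d\mu$. It is smaller than $e^{-Y_N}$, and the limiting mean of the difference tends to $0$ with $\varepsilon$. Thus $Y_N\to\tau_-$ in probability.

Since $\omega_j\ge0$, every $Y_j$ lies stochastically between $Y_N$ and $Y_1$. On the half-lines in (ii), it follows that $\sum_j\omega_j(\tau)\to0$ pointwise. It also follows that $Y_j$ avoids any given compact subset with probability tending to one, uniformly in $j$.

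For $k=0$, the claim follows from (5.3). For $k\ge1$, repeat the proof of (5.2), applying (5.1) only when $1\le j\le N-k$. This gives
$$\mathbb E|S_k(a)|^2\le k\max_j\mathbb E|a(Y_j)|^2+\int\Theta'\sum_j\omega_j\,d\tau\to0.\qquad∎$$

**5.5. Proof of Proposition 3.2 (iii).** Let $q_0=\mu(\{0\})$. Define $\mathfrak q(\log r(y)^2)=q(y)$, and extend $\mathfrak q$ continuously to $\mathbb R$ by $0$ below $\tau_-$ and by $1$ above $\tau_+$. Then $a'=\varsigma\circ\mathfrak q$ for some $\varsigma\in C_c^\infty(q_0,1)$. Write $\varsigma_m=\varsigma(m/N)$.

*Step 1: location of the pivots.* For $e^\tau=|z|^2$, Jensen's formula and Lemma 5.1 (a) give
$$2\Phi([T,-z])=\sum_j\mathbb E\max(Y_j,\tau).$$
After division by $N$, Lemma 4.2 shows that these convex functions converge on $(\tau_-,\tau_+)$ to $\max_\theta\int\log(\theta x+(1-\theta)e^\tau)d\mu$. This limit has derivative $\mathfrak q(\tau)$. Hence
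$$\frac1N\sum_j\mathbb P(Y_j\le\tau)\to\mathfrak q(\tau).$$
By monotonicity, this holds for all real $\tau$.

Suppose that $1-j/N\ge\mathfrak q(\tau)+\varepsilon$, and choose $\tau'>\tau$ with $\mathfrak q(\tau')<\mathfrak q(\tau)+\varepsilon/2$. Let $\chi$ increase linearly from $0$ to $1$ on $[\tau,\tau']$ and be constant elsewhere. Applying (5.3) to each $\chi(Y_i)$ separately and summing, we get
$$C\ge\sum_i\operatorname{Var}\chi(Y_i)\ge\mathbb P(Y_j\le\tau)\sum_{i\ge j}\mathbb P(Y_i>\tau')\ge\frac{\varepsilon N}4\,\mathbb P(Y_j\le\tau)$$
for large $N$. Thus $\mathbb P(Y_j\le\tau)\to0$. In the same way, $\mathbb P(Y_j>\tau)\to0$ if $1-j/N\le\mathfrak q(\tau)-\varepsilon$. Telescoping gives
$$\sum_{j:\ |1-j/N-\mathfrak q(\tau)|>\varepsilon}\omega_j(\tau)\to0\qquad\text{for all }\tau\in\mathbb R,\ \varepsilon>0.\tag{5.5}$$

*Step 2: linearization.* Apply (5.3) to $h_j(\tau)=a(\tau)-\varsigma_{N-j}\tau$. By (5.5), the integrand, summed over $j$, tends to zero pointwise. It is bounded by $Ce^{-\tau}$, so we only need to dominate it near $-\infty$.

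For a small fixed $\varepsilon$, put $j_0=\lfloor(1-q_0-3\varepsilon)N\rfloor$, so that $\varsigma_{N-j}=0$ for $j\ge j_0$. To the left of $\operatorname{supp}a'$, the integrand is then at most $Ce^{-\tau}\mathbb P(Y_{j_0}\le\tau)$.

For large $N$ we have $T^2\ge c\Pi$, where $\Pi$ is a projection of rank $n_0=\lceil(1-q_0-\varepsilon)N\rceil$. Pivots are monotone in the matrix, and the $j_0$-th pivot of $V^*\Pi V$ has law $\mathrm{Beta}(n_0-j_0+1,N-n_0)$. Hence $\mathbb Ee^{-2Y_{j_0}}\le C$, and the integrand is at most $Ce^\tau$ near $-\infty$. Dominated convergence gives
$$\operatorname{Var}\sum_j\big(a(Y_j)-\varsigma_{N-j}Y_j\big)\to0.\tag{5.6}$$

*Step 3: exact covariances.* Asymptotics of these covariances are obtained in [GS] by contour integrals, for $T$ bounded below. We need only an upper bound on the variance, and positivity gives it without that restriction.

Write $\widetilde Y_m=Y_{N-m}$ for $0\le m<N$, and $x_l=\sigma_l^2$. The Gelfand–Naimark formula (see [KK, GS]) states that, for distinct $u_0,\dots,u_{N-1}$,
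$$\mathbb E\exp\sum_m(u_m-m)\widetilde Y_m=c(x)\,\frac{\det(x_l^{u_m})}{\prod_{n<m}(u_m-u_n)}.$$
Let $\sum_{n<N}A_{mn}x^n$ be the polynomial that interpolates $x^m\log x$ at the points $x_l$. Differentiating the logarithm of the formula twice gives, for $m\ne n$,
$$\operatorname{Cov}(\widetilde Y_m,\widetilde Y_n)=-A_{mn}A_{nm}-(m-n)^{-2}.$$

Let $P(y)=\prod_l(y+x_l)=\sum_lb_ly^l$, and let $\zeta_y$ have the law $\mathbb P(\zeta_y=l)=b_ly^l/P(y)$. This variable is a sum of independent Bernoulli variables with parameters $y/(y+x_l)$. Hence $\zeta_y/N\to q(y)$ in probability.

The function $1/(x+y)$ is interpolated by $\frac{P(y)-P(-x)}{(x+y)P(y)}$. Therefore the coefficient of $x^n$ in the interpolant of $x^m/(x+y)$ is
$$(-1)^{m-n}y^{m-n-1}\big(\mathbb P(\zeta_y>n)-\mathbf 1_{n<m}\big).$$
Use $\log x=\int_0^\infty\big(\frac1{1+y}-\frac1{x+y}\big)dy$, and put $J_l=\int_0^\infty y^{l-1}P(y)^{-1}dy$. For $n<m$ we obtain
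$$-A_{mn}A_{nm}=\int_0^\infty y^{m-n}\mathbb P(\zeta_y\le n)\frac{dy}y\int_0^\infty y^{n-m}\mathbb P(\zeta_y>m)\frac{dy}y=\sum_{i=0}^{n}\sum_{i'=1}^{N-m}(b_{n-i}J_{n+i'})(b_{m+i'}J_{m-i}).$$

*Step 4: the limit.* The sum $\sum\widetilde Y_m=\log\det T^2$ is deterministic. Therefore
$$\operatorname{Var}\sum_m\varsigma_m\widetilde Y_m=\sum_{n<m}\frac{(\varsigma_m-\varsigma_n)^2}{(m-n)^2}-\sum_{n<m}(\varsigma_m-\varsigma_n)^2(-A_{mn}A_{nm}).\tag{5.7}$$
The first sum is a Riemann sum. For the second, use $b_lJ_{l+h}=\int y^h\,\mathbb P(\zeta_y=l)\,dy/y$. With $\zeta_y$ and $\zeta'_{y'}$ independent, it equals
$$\iint\sum_{i\ge0,\ i'\ge1}\Big(\frac y{y'}\Big)^{i+i'}\,\mathbb E\Big[\big(\varsigma_{\zeta'_{y'}-i'}-\varsigma_{\zeta_y+i}\big)^2\mathbf 1_{\zeta_y+i<\zeta'_{y'}-i'}\Big]\frac{dy\,dy'}{yy'}.$$
All terms are nonnegative. Restrict to $y<y'$, apply Fatou's lemma, and use
$$\sum_{i\ge0,\ i'\ge1}(y/y')^{i+i'}=\frac{yy'}{(y-y')^2}.$$
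Together with (5.6) and (5.7), this gives
$$\limsup\operatorname{Var}S_0(a)\le\frac12\iint_{[0,1]^2}\Big(\frac{\varsigma(p)-\varsigma(p')}{p-p'}\Big)^2dp\,dp'-\frac12\iint_{(0,\infty)^2}\Big(\frac{s(y)-s(y')}{y-y'}\Big)^2dy\,dy'.$$
Substitute $p=q(y)$ on $(q_0,1)$. By (A.1), the right side equals
$$\frac12\iint(s(y)-s(y'))^2\nu\,dy\,dy'+\int s^2\Big(\frac1{q-q_0}-\frac1q\Big)q'\,dy.$$
By (A.2), this is
$$\int s^2\,d\log r^2-\iint s(y)s(y')\nu\,dy\,dy'.$$
The first integral is $\mathcal E_0(a)$, which completes the proof. ∎

## Appendix A. The radial kernel

We have $r(y)^2=\big(\int(x+y)^{-1}d\mu\big)^{-1}-y$. Its derivative is positive by the strict Cauchy–Schwarz inequality, and its limits at $0$ and $\infty$ are $r_-^2$ and $r_+^2$.

Next, $\alpha(y,y')=(q(y)-q(y'))/(y-y')$ and $\alpha(y,y)=q'(y)$. Hence
$$\nu(y,y')=\frac{q'(y)q'(y')}{(q(y)-q(y'))^2}-\frac1{(y-y')^2}\ge0,\tag{A.1}$$
where the sign follows from $\alpha(y,y')^2\le\alpha(y,y)\alpha(y',y')$. Evaluating $\partial_y\log\alpha$ at $y'=0$ and $y'=\infty$ gives
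$$\int_0^\infty\nu(y,y')\,dy'=\frac1y-\frac{q'}{1-q}-\frac{q'}{q-q_0}=(\log r^2)'-\Big(\frac1{q-q_0}-\frac1q\Big)q'.\tag{A.2}$$
In particular,
$$\iint|s(y)s(y')|\,\nu\,dy\,dy'\le\int s^2\,d\log r^2\le\mathcal E_0(a_0).$$
Also $\frac{|k|}2|a(\tau)|^2\le\mathcal E_k(a)$ for every $\tau$, by (5.1). Thus $\mathcal V$ is a bounded quadratic form on $\mathcal H$.

## Appendix B. A null vector estimate

We prove that $\Phi$ is differentiable at $\xi\ne0$, and that (4.6) holds. Let $A=\operatorname{diag}(c_i)$ and $N\ge2$.

*The derivative as a probability.* Let $\tilde v$ be the vector of cofactors of the first row of $A+U$, and let $v=\tilde v/|\tilde v|$. Let $P:\mathbb C^N\to\mathbb C^{N-1}$ delete the first coordinate. Then
$$P(A+U)v=0,\qquad\det(A+U)=c_1\tilde v_1+(U\tilde v)_1.$$
Averaging over the phase of the first row of $U$ gives $\Phi=\mathbb E\log\max(c_1|\tilde v_1|,|(U\tilde v)_1|)$. Moreover, $c_1^2|v_1|^2-|(Uv)_1|^2=|Av|^2-1$.

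We show below that $v$ has a density on $\mathbb{CP}^{N-1}$. Since $A\ne1$, it follows that $\mathbb P(|Av|=1)=0$, and so
$$p_1:=2\partial_1\Phi=\mathbb P(|Av|>1).$$
The same holds for each coordinate. A convex function is differentiable wherever all its partial derivatives exist.

*The law of $v$.* The point $v$ is the almost surely unique zero of $P(A+U)v$ in $\mathbb{CP}^{N-1}$. The number $(U\tilde v)_1$ is $\det(A+U)$ with $c_1$ replaced by $0$, so it is almost surely nonzero. Where $(Uv)_1\ne0$, the map $U\mapsto PUv$ is a submersion, and the Kac–Rice formula follows from the coarea formula.

For fixed $v$, the vector $PUv$ is uniform on the unit ball of $\mathbb C^{N-1}$. This ball has the same volume as $\mathbb{CP}^{N-1}$. The density of $v$ with respect to the uniform probability measure is therefore
$$\varrho(v)=\mathbf 1_{|PAv|<1}\ \mathbb E\Big[\big|\det\big(P(A+U)|_{v^\perp}\big)\big|^2\ \Big|\ PUv=-PAv\Big].$$
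Given $Uv$, the restriction of $U$ to $v^\perp$ is a Haar isometry onto $(Uv)^\perp$. Put $\Sigma_x=\operatorname{diag}(xc_j^2+1-x)_{j\ge2}$. Formula (4.5) in dimension $N-1$ gives
$$\varrho(v)=\mathbf 1_{|PAv|<1}\,N\int_0^1\det\big(\Sigma_x-PAv(PAv)^*\big)dx=\mathbf 1_{|PAv|<1}\Big(\beta_0-\sum_{j\ge2}\beta_j|v_j|^2\Big),$$
where $\beta_0=N\int_0^1\det\Sigma_x\,dx$ and $\beta_j\ge0$.

*A small ball bound.* Let $E_j=\gamma|v_j|^2$, where $\gamma$ is an independent $\mathrm{Gamma}(N+1)$ variable, and let $h=\sum_{j\ge2}(c_j^2-1)E_j$. With respect to the law of independent standard exponentials, $(E_j)$ has density
$$\frac1N\,\mathbf 1_{E_1>h}\Big(\beta_0\sum_{j\ge1}E_j-\sum_{j\ge2}\beta_jE_j\Big).$$
Given $(E_j)_{j\ge2}$, the variable $E_1-h_+$ thus has density $(x+b)e^{-x}/(1+b)$ for some $b\ge0$. This density is at most $1$.

The event $|Av|>1$ is $(1-c_1^2)E_1<h$. For $c_1^2\le\frac12$, we obtain
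$$p_1\le2c_1^2\,\mathbb Eh_+\le2c_1^2\,\mathbb EE_1=2(N+1)c_1^2\,\mathbb E|v_1|^2.\tag{B.1}$$

*Delocalization.* Now take $\gamma$ with law $\mathrm{Gamma}(N)$ instead. The density of $(E_j)$ is then at most $\beta_0\mathbf 1_{E_1>h}\le\beta_0e^{\theta(E_1-h)}$. With $\epsilon=(1-\theta)/2$, Jensen's inequality gives
$$\exp\big(\epsilon N\,\mathbb E|v_1|^2\big)\le\mathbb Ee^{\epsilon E_1}\le\frac{\beta_0}{\epsilon\det\Sigma_\theta}.$$
Since $c_1\le1$, we have $\det\Sigma_\theta\ge e^{2\Psi_\theta}$.

To bound $\beta_0$, let $x'=(1-1/N)x$. Then $\Sigma_{x'}\ge(1-1/N)\Sigma_x$, so
$$e^{2\Psi}\ge(1-x')\det\Sigma_{x'}\ge\frac{\det\Sigma_x}{eN}.$$
Hence $\beta_0\le eN^2e^{2\Psi}$. By Lemma 4.2, $\Psi-\Psi_\theta\le u$, and therefore $N\,\mathbb E|v_1|^2\le C(\log N+u)$. With (B.1), this gives
$$p_1\le C(\log N+u)e^{\xi_1},$$
a bound that is trivial when $c_1^2>\frac12$.

Replacing $(\xi,\theta)$ by $(-\xi,1-\theta)$ preserves $u$ and changes $p_1$ to $1-p_1$. Thus $1-p_1\le C(\log N+u)e^{-\xi_1}$. The quantity $2\partial_1\Psi_\theta=\theta e^{\xi_1}/(\theta e^{\xi_1}+1-\theta)$ satisfies the same two bounds. This proves (4.6). ∎
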